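\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}

\newcommand{\eps}{\varepsilon}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\pa}{\partial}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Secular chaos\\ in the non-averaged spatial three-body problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

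\begin{document}
\maketitle

\emph{Abstract. } Take three bodies in space, two of which form a binary while the third follows a distant, strongly inclined ellipse. F\'ejoz and Guardia found a horseshoe in the averaged equations of this system. We prove that Newton's equations themselves have the corresponding symbolic dynamics, for all time and for all positive masses. Every sufficiently spaced, bi-infinite pattern of large excursions of the inner eccentricity is realized by a bounded, collisionless solution. The two Keplerian degrees of freedom are controlled by minimizing an action. When the inner masses are equal the octupolar term vanishes, and we split the separatrices with a term of higher order, whose Melnikov integral we compute in closed form.

\section{Introduction}

Chaotic motions of the three-body problem have mostly been constructed near escape or near collision \cite{Alekseev,Moeckel}. Near parabolic escape, Guardia, Mart\'in, Paradela and Seara \cite{GMPS} have obtained hyperbolic sets in the planar problem whenever the three masses are not all equal. See \cite{GP,CG} for partially hyperbolic dynamics and diffusion in the three-body problem. Less is known about triple systems which keep moving on two well separated ellipses of moderate outer eccentricity.

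In this \emph{lunar} regime, a circular inner orbit is unstable when it is sufficiently inclined. Jefferys and Moser \cite{JM} constructed hyperbolic tori there. F\'ejoz and Guardia \cite{FG} showed that the octupolar term splits the associated separatrices, so that the secular (that is, averaged and truncated) system has a horseshoe for almost all values of its parameters. Clarke, F\'ejoz and Guardia \cite[Appendix F]{CFG} corrected the Melnikov potential, and their formula has no zero in the relevant range. See also \cite{Martinusi} for a massless inner body. These results have two limitations.
\begin{itemize}
\item The horseshoe belongs to the secular system. For the three-body problem itself, \cite{FG} gives a normally hyperbolic cylinder with boundary and a transverse homoclinic channel. The semi major axes are no longer first integrals, and an orbit which follows a prescribed itinerary might eventually drift out of the region under control.
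\item The octupolar term is proportional to $m_0-m_1$, so it gives no splitting when the inner masses are equal.
\end{itemize}

We remove both. Our main result, Theorem~\ref{thm:main}, provides for all masses a compact invariant set of the full problem (reduced by translations and rotations) which factors onto a shift of positive entropy. It holds for every outer eccentricity in $(0,1)$ and every unstable inclination other than $90^\circ$, prograde or retrograde. We obtain a semiconjugacy, and do not claim that this set is hyperbolic in the Keplerian directions. Nor do we prove the drift of the outer semi major axis expected in \cite{FG}: along our orbits both axes stay nearly constant forever.

\section{The secular Hamiltonian on an energy level}\label{sec:secular}

Let $m_0,m_1,m_2>0$ be the masses and $(q_j,p_j)_{j=1,2}$ the Jacobi coordinates. Put $M_1=m_0+m_1$, $M_2=M_1+m_2$, $\mu_1=m_0m_1/M_1$, $\mu_2=M_1m_2/M_2$ and
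\[
\sigma_0=\frac{m_0}{M_1},\quad \sigma_1=\frac{m_1}{M_1},\quad
\sigma_n=\sigma_0^{n-1}+(-1)^n\sigma_1^{n-1}\ (n\ge2),\quad
\kappa=\sigma_0\sigma_1,\quad m=\frac{m_2}{M_2}<1 .
\]
We write $a_j,e_j$ for the osculating semi major axes and eccentricities, $(\ell_j,L_j,g_j,G_j)$ for the Delaunay variables, and $\iota$ for the mutual inclination.

Fix an energy $\EE<0$. Choose the three units so that $\mu_2=1$, the gravitational constant is $1/M_2$, and the inner Kepler energy $F_1(L_1)$ equals $\EE$ at $L_1=1$. If $a_0$ and $n_1$ are the inner semi major axis and mean motion at $L_1=1$, then
\begin{equation}\label{eq:units}
a_1=a_0L_1^2,\qquad F_1=-\frac{n_1}{2L_1^2},\qquad \frac1{n_1}=\mu_1a_0^2=\frac{\kappa a_0^2}{m}.
\end{equation}

Fix the angular momentum, of norm $C=1/\eps\gg1$, and eliminate the nodes. Angles in both orbital planes are measured from the ascending node of the inner plane on the outer one. Let $(r,u)$ be the polar coordinates of $q_2$, with momenta $(p_r,G_2)$, and let $\zeta$ be the angle between $q_1$ and $q_2$. The reduced Hamiltonian has four degrees of freedom and equals
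\begin{equation}\label{eq:F}
F=F_1+F_2+V,\quad F_2=\frac{p_r^2}2+\frac{G_2^2}{2r^2}-\frac1r,\quad
V=-\kappa\sum_{n\ge2}\sigma_n\frac{|q_1|^n}{r^{n+1}}P_n(\cos\zeta),
\end{equation}
where the $P_n$ are the Legendre polynomials. For the inner body we use $L_1$, the mean longitude $\ell_1+g_1$ and the Poincar\'e variables $x=\sqrt{2(L_1-G_1)}\,(\cos g_1,-\sin g_1)$. As in \cite{FG} we put $\Ga=C-G_2$. Then
\begin{equation}\label{eq:cosi}
G_1\cos\iota=\Ga+\frac{\Ga^2-G_1^2}{2G_2}=\Ga+O(\eps).
\end{equation}
So in the limit $\eps=0$, the variables $(\ell_1,L_1,g_1,G_1,-u,\Ga)$ are the spatial Delaunay variables of the inner body, in a frame whose first axis is along $q_2$ and whose third axis is normal to the outer plane.

Throughout, $(x,\Ga)$ ranges over a compact subset of $\{|\Ga|<1-|x|^2/2\}$, and $e_2$ over a compact subset of $(0,1)$. For analytic functions of the slow variables, $O(\eps^k)$ refers to a complex neighborhood independent of $\eps$, so such estimates may be differentiated. The symbol $O(\eps^\infty)$ denotes a function which, on the real domain, is smaller than every power of $\eps$ together with each of its derivatives.

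Given actions $I=(I_1,I_2)$, define $\Lambda$ and the parameters $p=(h,s)$ by
\begin{equation}\label{eq:hs}
F_1(I_1)-\EE=\frac1{2\Lambda^2}=\frac{\eps^2(1-s^2)}2,\qquad
h=\frac{\Lambda-I_2}{\eta},\qquad\text{where}\quad \eta=\frac38\kappa a_0^2\eps^3 .
\end{equation}

\begin{lemma}\label{lem:NF}
For small $\eps$ there are symplectic coordinates $(x,\ga,\Ga,\theta,I)$, with $\ga\in\TT$ and $\theta\in\TT^2$, in which the level $F=\EE$ has the equation
\begin{equation}\label{eq:level}
H(x,\ga,\Ga,s)-h+O(\eps^\infty)=0 .
\end{equation}
On this level, $x,\ga,\Ga,s,I_1$ differ by $O(\eps)$ from the osculating values of $x,-g_2,\Ga,e_2,L_1$. The \emph{secular Hamiltonian} $H$ is analytic and bounded uniformly in $\eps$. It is invariant under $(g_1,\ga)\mapsto(-g_1,-\ga)$ and $(g_1,\ga)\mapsto(g_1+\pi,\ga+\pi)$, and also under $\ga\mapsto\ga+\pi$ if $m_0=m_1$.
\end{lemma}

\begin{proof}
\emph{Inner averaging.} In the scaled radial variables $(\eps^2r,p_r/\eps)$ we have $V=O(\eps^6)$, and a Poisson bracket with $F_2$ gains a factor $\eps^3$. We remove the inner mean longitude by successive Lie transforms with generators of zero mean. Each step gains a factor $\eps^3$. Let the $j$-th step use a fraction $2^{-j-1}$ of the analyticity width, and let the number of steps tend to infinity slowly enough as $\eps\to0$. We obtain $F_1+F_2+\bar V+O(\eps^\infty)$, where $\bar V=O(\eps^6)$ is independent of the inner mean longitude.

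\emph{The true anomaly as time.} Put $I_1=L_1$ and replace $(r,p_r)$ by $(A,v)$, where
\begin{equation}\label{eq:w}
\frac1r=w:=\frac{1+e\cos v}{A^2},\qquad p_r=\frac{e\sin v}{A},\qquad e=\sqrt{1-A^2/\Lambda^2}.
\end{equation}
For fixed $I_1$ one has $dp_r\wedge dr=d(\Lambda-A)\wedge dv$ and $\oint p_r\,dr=2\pi(\Lambda-A)$. So the change extends to a symplectic one, in which the inner mean longitude is shifted by a function of $(A,v,I_1)$ and becomes $\theta_1$. Its derivatives are bounded by powers of $1/\eps$. Put
\[
\theta_2=v,\qquad I_2=\Lambda-A+G_2,\qquad \ga=v-u .
\]
Since $F_1+F_2-\EE=(G_2^2-A^2)/(2r^2)$, the energy level is $A^2=G_2^2+2r^2\bar V+O(\eps^\infty)$. Here $r^2\bar V=O(\eps^2)$ is analytic in $\eps A$, so we can solve for $A=G_2+D+O(\eps^\infty)$, with $D=D(x,\ga,\Ga,v,s)=O(\eps^3)$. The level is thus
\[
I_2-\Lambda(I_1)+D+O(\eps^\infty)=0,
\]
and $e=s+O(\eps)$ on it.

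\emph{Outer averaging.} We remove $v$ from $I_2-\Lambda+D$ in the same way as in the first step. This leaves $I$ and $v$ unchanged and replaces $D$ by $\eta H+O(\eps^\infty)$.

The Hamiltonian \eqref{eq:F} is invariant under the antisymplectic involution which changes the signs of $\ell_1,g_1,p_r,u$, and under $(g_1,u)\mapsto(g_1+\pi,u+\pi)$. If $m_0=m_1$ it is also invariant under $u\mapsto u+\pi$, because $\sigma_n=0$ for odd $n\ge 3$. Generators of zero mean are odd under the first map and invariant under the others. Hence their flows commute with these maps, and $H$ inherits the symmetries.
\end{proof}

The orbits of a Hamiltonian flow on a regular level depend only on that level. We may therefore use the left hand side of \eqref{eq:level} as Hamiltonian. The corresponding time is $\tau=\eta v$.

\subsection{The first and fourth harmonics}

With $G_1=1-|x|^2/2$ and $e_1^2=1-G_1^2$, define
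\[
E=e_1\ee^{\ii\ga}\Big(\cos g_1+\ii\frac{\Ga}{G_1}\sin g_1\Big),\quad
J=-\ii\sqrt{G_1^2-\Ga^2}\,\ee^{\ii\ga},\quad
z=e_1\sqrt{1-\Ga^2/G_1^2}\,\sin g_1 .
\]
Then $(E,z)$ and $(J,\Ga)$, seen in $\mathbb C\times\RR$, are the eccentricity vector and the angular momentum of an ellipse with $L_1=1$ and longitude of the node $\ga$. We say that a function has \emph{weight} $k$ if it is $\ee^{\ii k\ga}$ times a function independent of $\ga$. The following functions have weights $0,2,1,4,4$:
\begin{align*}
K&=\Ga^2+2e_1^2-5z^2-\tfrac13, &
S&=5E^2-J^2,\\
Q_1&=E(1-8e_1^2+35z^2-5\Ga^2)-10\Ga zJ, &
\NN&=\tfrac1{48}(-205E^4+390E^2J^2+7J^4),\\
Q_4&=\tfrac1{6m}\NN-\tfrac1{128}\{\{K,S\},S\}.
\end{align*}
Our sign convention is $\{\ga,\Ga\}=1$. The function $\NN$ comes from averaging over the inner orbit at second order. Terms of this kind are known from Hill's problem \cite{LP}, and we prove the formula that we need in Section~\ref{sec:computations}.

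\begin{lemma}\label{lem:inner}
In the Kepler problem $\frac12|p|^2-1/|q|$, let $\langle\cdot\rangle$ be the time average, $Z=q_x+\ii q_y$, and $\chi$ the time primitive of $Z^2-\langle Z^2\rangle$ with zero mean. On ellipses of semi major axis $1$, one has $\frac12\langle\{Z^2,\chi\}\rangle=\NN$.
\end{lemma}

\begin{lemma}\label{lem:expansion}
Let $H_0$ be the average of $H$ over $\ga$. Then $H_0=-K+O(\eps)$ and
\begin{equation}\label{eq:oct}
H=H_0-\tfrac58(\sigma_0-\sigma_1)a_0s\,\eps^2\Re Q_1+O(\eps^3).
\end{equation}
If $m_0=m_1$, the coordinates of Lemma~\ref{lem:NF} can be chosen so that
\begin{equation}\label{eq:four}
H=H_0+H_2+2\eta^2s^4\Re Q_4+O(\eps^7),
\end{equation}
where $H_2=O(\eps^4)$ contains only the weights $\pm2$.
\end{lemma}

\begin{proof}
In the inner averaging, the terms linear in $V$ contribute only $\langle V\rangle$, because brackets with $F_2$ preserve zero means. The next contribution is $\frac12\langle\{V,\chi_1\}\rangle=O(\eps^{12})$, where $\chi_1$ is the first generator. All others are $O(\eps^{15})$. Neither $V$ nor $\chi_1$ depends on $p_r$, so
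\[
\bar V=\sum_{n=3}^6\frac{V_n}{r^n}+O(\eps^{14}),
\]
with bounded coefficients $V_n$ independent of $(r,p_r)$. Put $e_u=\Re(E\ee^{-\ii v})$ and $j_u=\Re(J\ee^{-\ii v})$. By \eqref{eq:cosi} and the classical Keplerian averages of the quadrupole and the octupole, we have, up to $O(\eps)$,
\begin{align*}
V_3&=-\tfrac14\kappa a_0^2\,(1-6e_1^2+15e_u^2-3j_u^2)
=-\tfrac38\kappa a_0^2\big(K+\Re(S\ee^{-2\ii v})\big),\\
V_4&=-\tfrac5{16}\kappa\sigma_3a_0^3\,e_u(-3+24e_1^2-35e_u^2+15j_u^2).
\end{align*}
Solving $A^2=G_2^2+2r^2\bar V$ gives
\begin{equation}\label{eq:D}
D=\frac1{G_2}\sum_{n=3}^6w^{n-2}V_n+D'+O(\eps^9),\qquad
D'=\Big(\frac{w\,\pa_Aw}{G_2^2}-\frac{w^2}{2G_2^3}\Big)V_3^2=O(\eps^7),
\end{equation}
where $w$ is evaluated at $A=G_2$. The leading term is
\[
P=\frac{wV_3}{G_2}=-\eta(1+s\cos v)\big(K+\Re(S\ee^{-2\ii v})\big)+O(\eps^4).
\]
Since $V_3$ has only the weights $0,\pm2$, the average of $P$ over $v$ has weight $0$ exactly. Using $\Re(\bar EJ)=-\Ga z$, one finds that the part of weight $1$ of $V_4$ is $-\frac{15}{128}\kappa\sigma_3a_0^3Q_1\ee^{-\ii v}+O(\eps)$. The average of $(1+s\cos v)^2\ee^{-\ii kv}$ is $s$ for $k=1$ and $0$ for $k=3$. As $\sigma_3=\sigma_0-\sigma_1$, this proves \eqref{eq:oct}.

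Now let $m_0=m_1$. All weights are even, $V_4=0$, and the error in \eqref{eq:D} is $O(\eps^{11})$. Say that a function has \emph{degree} at most $d$ if its Fourier series involves only monomials $\ee^{\ii k(\ga-v)+\ii lv}$ with $|l|\le d$. The $V_n$ have degree $0$ and $w$ has degree $1$. Degrees add under products and brackets, and do not increase under integration in $v$. A function of degree at most $d$ which is independent of $v$ has only weights $|k|\le d$. Up to $O(\eps^{10})$, the outer averaging produces the following terms of $\eta H$:
\[
\begin{array}{c|ccccc}
\text{origin}&P&\text{quadratic in }P&w^3V_5/G_2+D'&\text{cubic in }P&w^4V_6/G_2\\\hline
\text{size}&\eps^3&\eps^6&\eps^7&\eps^9&\eps^9\\
\text{degree at most}&1&2&3&3&4
\end{array}
\]
Only the last one contains the weights $\pm4$. Since $\sigma_5=0$, the coefficient $V_6$ is the second order average of the quadrupole. The part of weight $2$ of the quadrupole is $-\frac38\kappa a_0^2Z^2\ee^{-2\ii v}/r^3$ at leading order. By Lemma~\ref{lem:inner} and \eqref{eq:units}, the part of weight $4$ of $V_6$ is therefore
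\[
\frac1{n_1}\Big(\frac38\kappa a_0^2\Big)^2\NN\ee^{-4\ii v}+O(\eps)
=\frac8{3m}\Big(\frac38\kappa a_0^2\Big)^3\NN\ee^{-4\ii v}+O(\eps).
\]
The average of $(1+s\cos v)^4\ee^{-4\ii v}$ is $s^4/16$, so this contributes $\eta^2s^4\NN/(6m)+O(\eps^7)$ to $H$.

If $P=\sum \hat P_k\ee^{\ii kv}$, the term quadratic in $P$ is $\sum_{k>0}\frac{\ii}k\{\hat P_k,\hat P_{-k}\}$. Only $k=1$ gives nonzero weights, and $\hat P_{-1}=\overline{\hat P_1}=-\frac12\eta s(K+S/2)+O(\eps^4)$. So its part of weight $2$ is $\frac{\ii}8\eta^2s^2\{K,S\}+O(\eps^7)$. Altogether,
\[
H=H_0-\{K,\psi\}+H_2+2\eta^2s^4\Re\frac{\NN}{6m}+O(\eps^7),\qquad
\psi=\frac{\eta s^2}4\Im S,
\]
with $H_2$ as in the statement.

Compose with the time-one map of $-\psi$. This map preserves $I$, $v$ and the symmetries. It removes $-\{K,\psi\}$, changes $H_2$ by terms of the same type, and adds $\frac12\{\{K,\psi\},\psi\}+O(\eps^7)$. The double bracket has weights $0,\pm4$, and its contribution of weight $4$ is $-\frac1{128}\eta^2s^4\{\{K,S\},S\}$. This proves \eqref{eq:four}.
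\end{proof}

The term quadratic in $P$ is Brown's correction \cite{Brown,LKD}. Tremaine \cite{Tremaine} observed that, at its own order, a change of variables removes its dependence on $\ga$. What matters here is the trace that it leaves at the next order.

\section{The quadrupolar separatrices}\label{sec:quad}

The Hamiltonian $-K$ conserves $\Ga$. The brackets of the angular momentum and eccentricity vectors give, on $\Ga=c$, the equations
\begin{equation}\label{eq:kozai}
\dot E=6\ii zJ+2\ii cE,\qquad \dot J=10\ii zE-2\ii cJ,\qquad \dot z=4\Im(\bar JE).
\end{equation}
(See \cite{KDM} for this vectorial point of view.) Assume that $0<c^2<3/5$. Since
\[
K=c^2-\tfrac13+2x_1^2-(3-5c^2)x_2^2+O(|x|^4),
\]
the circle $\{x=0,\ \Ga=c\}$ is a hyperbolic periodic orbit of $-K$. It has energy $h=\frac13-c^2$, period $\pi/|c|$ and exponent
\[
\lambda=\sqrt{24-40c^2}.
\]
Its separatrices form a figure eight in the $x$-plane. They were computed in Delaunay variables in \cite{FG,CFG}. In our variables they read as follows.

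\begin{lemma}\label{lem:sep}
The homoclinic solution with $g_1=\pm\pi/2$ and $\ga=\ga^0$ at $\tau=0$ is
\[
z=\pm\frac{\lambda}{\sqrt{60}\,\cosh\lambda\tau},\qquad
E=\sqrt{\tfrac32}\,z\,\ee^{\ii(\varphi-2c\tau)},\qquad
J=-\sqrt{\tfrac23}\,b\,\ee^{\ii(\varphi-2c\tau)},
\]
where $b=c+\ii\dot z/(4z)$ and $\varphi=\ga^0+\frac\pi2\operatorname{sign}c$. Along it, $e_1=\sqrt{1-\frac53c^2}\,/\cosh\lambda\tau$.
\end{lemma}

\begin{proof}
These functions satisfy
\begin{equation}\label{eq:zb}
\dot z^2=\lambda^2z^2-60z^4,\qquad \dot b=-15\ii z^2,\qquad
b^2=2cb-\tfrac32(1-c^2)+\tfrac{15}4z^2 .
\end{equation}
Equations \eqref{eq:kozai} follow by substitution, as do the constraints $\Re(\bar EJ)+cz=0$ and $|E|^2+z^2+|J|^2+c^2=1$. Finally, $e_1^2=|E|^2+z^2=\frac52z^2$.
\end{proof}

Note that $\pa_{G_1}K\ne0$ at $\tau=0$, and that
\begin{equation}\label{eq:dGa}
\pa_\Ga K=2\Ga\,(1+5e_1^2\sin^2g_1/G_1^2)\neq0
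\end{equation}
near the separatrices. So $\{g_1=\pm\pi/2\}$ and $\{\ga=\text{const}\}$ are transverse sections.

\section{Splitting of separatrices for all masses}\label{sec:splitting}

For a function $f$ of nonzero weight, define along the solutions of Lemma~\ref{lem:sep} the Melnikov integral
\[
\MM[f](\ga^0)=\lim_{\rho\to0^+}\int_\RR\ee^{-\rho|\tau|}f\,d\tau .
\]
The limit exists because $c\ne0$. The convergence factor is needed because $Q_4$ does not vanish on the periodic orbit.

\begin{proposition}\label{prop:Melnikov}
For $0<c^2<3/5$,
\[
\MM[Q_1]=\pm\frac{\pi\,(24-37c^2)}{12\sqrt{10}\,\cosh(\pi c/\lambda)}\,\ee^{\ii\varphi},\qquad
\MM[Q_4]=-\frac{919-360m}{6480\,m}\;\frac{\pi c\,(1-c^2)}{\sinh(4\pi c/\lambda)}\,\ee^{4\ii\varphi}.
\]
In particular, neither integral vanishes, whatever the masses.
\end{proposition}

The proof is in Section~\ref{sec:computations}. The first formula is that of \cite[Appendix F]{CFG}.

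From now on we fix a compact set
\[
\KK\subset\{(s_0,c):\ 0<s_0<1,\ 0<c^2<3/5\}.
\]
All estimates are uniform for $(s_0,c)\in\KK$. We put $p^0=(\frac13-c^2,s_0)$ and let $I^0$ be the corresponding actions. By \eqref{eq:dGa}, for $p=(h,s)$ near $p^0$ and any $\ga_*$, the flow of $H$ on the level $H=h$ has a return map $f_p$ to $\{\ga=\ga_*\}$. It is an area preserving map of a fixed neighborhood of the figure eight into the $x$-plane, with a saddle $x^0(p)=O(\eps)$.

\begin{corollary}\label{cor:splitting}
For all masses and small $\eps$, one can choose $\ga_*\in\{0,\pi/2\}$ so that $f_p$ has two homoclinic orbits $(x_n^\pm(p))_{n\in\ZZ}$ with the following properties.
\begin{enumerate}
\item The point $x_0^\pm$ lies on $\{g_1=\pm\pi/2\}$, and is $O(\eps)$-close to the tip of the corresponding loop of the figure eight.
\item On a fixed complex neighborhood of $p^0$, the $x_n^\pm$ are analytic and converge to $x^0$ exponentially fast as $|n|\to\infty$, uniformly in $\eps$.
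\item At $p=p^0$, the stable and unstable curves cross at $x_0^\pm$ at an angle at least $\mathrm{const}\cdot\eps^2$ if $m_0\neq m_1$, and at least $\mathrm{const}\cdot\eps^6$ if $m_0=m_1$.
\end{enumerate}
In particular the secular system has a horseshoe.
\end{corollary}

\begin{proof}
Fix a loop. In the section $\{g_1=\pm\pi/2,\ H=h\}$, the invariant manifolds of the periodic orbit are graphs $\Ga=\Ga^{u,s}(\ga)$. Let $d=\Ga^u-\Ga^s$. The involution $(g_1,\ga)\mapsto(\pi-g_1,2\ga_*-\ga)$ reverses the flow for $\ga_*=\pi/2$, and also for $\ga_*=0$ if $m_0=m_1$. For these values, $d(\ga_*)=0$. The resulting homoclinic point is the intersection of the unstable curve of $f_p$ with the line $g_1=\pm\pi/2$. This intersection is uniformly transverse, so the stable manifold theorem with parameters gives the first two claims.

The Hamiltonian $H_0$ is integrable, and has a periodic orbit and separatrices close to those of $-K$. Let $\MM_\eps$ be the analogue of $\MM$ for $H_0$ at $p=p^0$. It maps a function of weight $k$ to a multiple of $\ee^{\ii k\ga}$, and $\MM_\eps[Q_j]=\MM[Q_j]+O(\eps)$. With $H'=H-H_0$, Melnikov's formula reads
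\[
d=-\pa_\ga\MM_\eps[H']+O(\|H'\|^2).
\]
To justify the convergence factor, consider the first variation of $\Ga$ along either manifold. Its time derivative is $-\pa_\ga H'$. It is asymptotic to the first variation along the periodic orbit, which is $-H'/\pa_\Ga H_0$ by conservation of energy. This periodic function has zero mean, so it leaves no boundary term as $\rho\to0$.

If $m_0\ne m_1$, then \eqref{eq:oct} and Proposition~\ref{prop:Melnikov} give $d=b_1\eps^2\cos\ga+O(\eps^3)$, with $b_1$ bounded away from zero. We take $\ga_*=\pi/2$.

If $m_0=m_1$, then $\|H'\|^2=O(\eps^8)$, and \eqref{eq:four} gives
\[
d(\ga)=d_2(\ga)+b_4\eps^6\sin4\ga+O(\eps^7),
\]
where $d_2$ is a combination of $\cos2\ga$ and $\sin2\ga$, and $b_4$ is bounded away from zero. Whatever $d_2$ is,
\[
d'(0)+d'(\pi/2)=8b_4\eps^6+O(\eps^7).
\]
So $|d'(\ga_*)|\ge3|b_4|\eps^6$ for at least one $\ga_*\in\{0,\pi/2\}$. By the symmetry $g_1\mapsto g_1+\pi$, the same $\ga_*$ serves for both loops.

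In both cases, passing from the section $\{g_1=\pm\pi/2\}$ to $\{\ga=\ga_*\}$ changes the angle by a bounded factor.
\end{proof}

\subsection{Symbolic dynamics for the non-averaged Hamiltonian}

By \eqref{eq:dGa}, the exact equation \eqref{eq:level} can be solved for $\Ga$, and $\ga$ can be used as time. Let $\PP$ be the return map of the three-body problem to $\{F=\EE,\ \ga=\ga_*\}$, in the coordinates $(x,\theta,I)$. It is the period map of a time periodic Hamiltonian, hence exact symplectic.

Let $\Sigma_N\subset\{0,+,-\}^\ZZ$ be the set of sequences $\omega$ whose nonzero symbols are at least $2N$ places apart. The symbol $0$ stands for a turn of the outer pericenter without a new excursion, and $\pm$ for an excursion along the corresponding loop. With $x^0_n=x^0$, and everything evaluated at $p^0$, put
\[
\bar x_n(\omega)=x^0+\sum_{j\in\ZZ}\big(x_{n-j}^{\omega_j}-x^0\big).
\]

\begin{proposition}\label{prop:shadow}
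For small $\eps$ there is an integer $N=O(\log(1/\eps))$ such that, for every periodic $\omega\in\Sigma_N$, the map $\PP$ has a periodic orbit $(x_n,\theta^n,I^{(n)})$ with
\begin{equation}\label{eq:shadow}
|x_n-\bar x_n(\omega)|+|I^{(n)}-I^0|\le\eps^{14}\qquad\text{for all }n\in\ZZ.
\end{equation}
\end{proposition}

The point is that the bound does not depend on the period. We prove the proposition in Section~\ref{sec:shadow}. It yields the main result.

\begin{theorem}\label{thm:main}
Fix any masses $m_0,m_1,m_2>0$, an energy $\EE<0$ and a compact set $\KK$ as above. For every large enough angular momentum $C$ there is an integer $N=O(\log C)$ such that the following holds for every $(s_0,c)\in\KK$.
\begin{enumerate}
\item The return map $\PP$ of the spatial three-body problem has a compact invariant set $\XX$, and there is a continuous surjection $\XX\to\Sigma_N$ which semiconjugates $\PP$ to the shift.
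\item Every periodic sequence is the image of a periodic point of $\PP$.
\item Consider the solution through a point of $\XX$ with image $\omega$, and let $t_n$ be the physical times at which it crosses the section. It is defined for all $t\in\RR$, and
\begin{gather*}
e_1(t)=\sqrt{1-\tfrac53c^2}\sum_{n:\ \omega_n\ne0}\frac1{\cosh\nu(t-t_n)}+o(1),\qquad
\sqrt{1-e_1^2}\,\cos\iota=c+o(1),\\
a_1=a_0+o(1),\qquad a_2=\frac{C^2}{1-s_0^2}\,(1+o(1)),\qquad e_2=s_0+o(1),
\end{gather*}
where $\nu=\frac38\kappa a_0^2(1-s_0^2)^{3/2}\lambda\,C^{-6}$. If $\omega_n=\pm$, then $g_1(t_n)=\pm\pi/2+o(1)$. The errors tend to $0$ as $C\to\infty$, uniformly in $t\in\RR$ and in the solution.
\end{enumerate}
In particular, for all masses, every negative energy and every large enough angular momentum, the reduced flow has positive topological entropy on a compact invariant set without collisions.
\end{theorem}

\begin{proof}
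Let $\XX$ be the set of points whose full orbit satisfies \eqref{eq:shadow} for some $\omega\in\Sigma_N$. It is invariant. It is compact, because $\Sigma_N$ and $\TT^2$ are compact and $\bar x_n$ is continuous in $\omega$. Each of the points $x_0^\pm$ is at a distance bounded below from all the other points $x_j^{\pm}$ and from $x^0$. Hence $\omega_n$ is a locally constant function of $x_n$. This defines a continuous semiconjugacy. Its image is compact and contains the periodic sequences, which are dense in $\Sigma_N$. The first two claims follow.

Between two crossings, the solution is $O(\eps^\infty)$-close to an orbit of $H$ with $p=p^0+O(\eps^8)$ which starts $\eps^{14}$-close to $\bar x_n(\omega)$. As $\eps\to0$, the homoclinic orbits of Corollary~\ref{cor:splitting} approach those of Lemma~\ref{lem:sep} on bounded intervals of $\tau$. They also tend at a uniform exponential rate to a periodic orbit on which $e_1=o(1)$ and $\Ga=c+o(1)$. With Lemma~\ref{lem:NF} and \eqref{eq:cosi}, this gives the third claim, with $\lambda(\tau(t)-\tau(t_n))$ in place of $\nu(t-t_n)$. Now
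\[
\frac{dv}{dt}=\frac A{r^2}+O(\eps^7)=\eps^3(1+s_0\cos v)^2(1+O(\eps)),
\]
so that $\lambda(\tau(t)-\tau(t_n))=(1+O(\eps))\,\nu(t-t_n)+O(\eta)$, as required.

Finally, the shift on $\Sigma_N$ has entropy at least $(\log3)/(2N)$, and the return times on $\XX$ are bounded.
\end{proof}

\section{Proof of Proposition \ref{prop:shadow}}\label{sec:shadow}

We eliminate the hyperbolic variables by a boundary value problem in the manner of Shilnikov \cite{Shilnikov}, and then minimize the action over the Keplerian angles. That minimizing orbits of a nearly integrable convex system have nearly constant actions is an idea of Bernstein and Katok \cite{BK} and Mather \cite{Mather}. It applies here because the twist turns out to be definite. It requires no information on the part of $\PP$ which depends on $\theta$, apart from its smallness.

Put $\delta=\eps^k$, where $k$ is a large constant. The letter $\Pi$ denotes various powers of $1/\eps$ whose exponents \emph{do not depend on $k$}. We take $k$ large with respect to these exponents, and then $\eps$ small. Let $\mu=\mu(p)$ be the unstable multiplier of $x^0(p)$, and let $\mu_*>1$ be a uniform lower bound for $|\mu|$. We define $N$ as the least integer with $\mu_*^{-N}\le\delta^2$. Then $N=O(\log(1/\eps))$, and in particular $N\le\Pi$.

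Dropping the remainder in \eqref{eq:level} gives $\PP=\PP_0+O(\eps^\infty)$, where
\[
\PP_0(x,\theta,I)=\big(f_p(x),\ \theta-T_1(x,p)\nabla h(I)+T_2(x,p)\nabla s(I),\ I\big).
\]
Here $T_1$ is the return time of the flow of $H$, and $T_2=\int_0^{T_1}\pa_sH\,d\tau$. Both are analytic and bounded. By Section~\ref{sec:quad},
\begin{equation}\label{eq:period}
T_1(x^0(p),p)=\frac{\pi}{\sqrt{1/3-h}}+O(\eps).
\end{equation}

Choose affine symplectic coordinates $(\alpha,\beta)$ in the $x$-plane, analytic in $p$, in which $x^0=0$ and $Df_p(0)=\operatorname{diag}(\mu^{-1},\mu)$. Under this change, the Liouville form of the plane becomes $\beta\,d\alpha$ plus an exact form plus a combination of $dh$ and $ds$. So, after shifting $\theta$ by a combination of $\nabla h$ and $\nabla s$ with bounded analytic coefficients, the full Liouville form is $\beta\,d\alpha+I\cdot d\theta$ up to an exact form. This preserves the shape of $\PP_0$ and formula \eqref{eq:period}. We keep the same notation.

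A \emph{block} is a segment $(x_n^\sigma(p))_{-n_-\le n\le n_+}$, with $\sigma\in\{0,+,-\}$ and $N\le n_\pm\le2N$. Let $\bar n=n_-+n_+$ be its length, and let $\Theta(I)\in\RR^2$ be the total increment of $\theta$ under $\PP_0$ along it.

\begin{lemma}\label{lem:twist}
For every block and every $\xi\in\RR^2$, one has $-\xi\cdot D\Theta(I^0)\xi\ge|\xi|^2$.
\end{lemma}

\begin{proof}
By the second claim of Corollary~\ref{cor:splitting},
\[
\Theta=\bar n\,(-\bar T_1\nabla h+\bar T_2\nabla s),\qquad \bar T_j(p)=T_j(x^0(p),p)+O(1/N),
\]
on a fixed complex neighborhood of $p^0$. By \eqref{eq:period}, $\bar T_1$ and $\pa_h\bar T_1$ are positive and bounded away from zero at $p^0$. From \eqref{eq:hs},
\[
\Lambda'=-\Lambda^3F_1',\qquad \Lambda''=3\Lambda^5F_1'^2-\Lambda^3F_1''\asymp\eps^{-5}.
\]
Hence $D^2h(\xi,\xi)=\Lambda''\xi_1^2/\eta\asymp\eps^{-8}\xi_1^2$, whereas $ds(\xi)=O(\eps^{-2}\xi_1)$ and $D^2s(\xi,\xi)=O(\eps^{-4}\xi_1^2)$. Therefore
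\begin{align*}
-\frac{\xi\cdot D\Theta\,\xi}{\bar n}
&=\pa_h\bar T_1\,dh(\xi)^2+\bar T_1\,D^2h(\xi,\xi)+O\big(\eps^{-2}|\xi_1\,dh(\xi)|+\eps^{-4}\xi_1^2\big)\\
&\ge\mathrm{const}\cdot\big(dh(\xi)^2+\eps^{-8}\xi_1^2\big).
\end{align*}
This exceeds $|\xi|^2$, because $\xi_2=\Lambda'\xi_1-\eta\,dh(\xi)$ with $\Lambda'=O(\eps^{-3})$.
\end{proof}

\begin{lemma}\label{lem:gen}
There is $\varrho=1/\Pi$ with the following property. For every block there are a vector $\varpi\in\RR^2$ and a smooth function
\[
W(\alpha,\beta',\theta,\theta')=W_0(y)+R(\alpha,\beta',\theta,y),\qquad y=\theta'-\theta-\varpi,
\]
defined for $|\alpha|,|\beta'|\le\delta$, $\theta\in\TT^2$ and $|y|\le\varrho$, such that
\begin{equation}\label{eq:W}
|y|^2/\Pi\le W_0(y)\le\Pi|y|^2,\qquad |D^jR|\le\Pi\delta^{3-j}\quad(j=0,1,2),
\end{equation}
and such that the relations
\begin{equation}\label{eq:gen}
\beta=\pa_\alpha W,\qquad \alpha'=\pa_{\beta'}W,\qquad I=I^0+\pa_\theta W,\qquad I'=I^0-\pa_{\theta'}W
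\end{equation}
imply $\PP^{\bar n}(\alpha,\beta,\theta,I)=(\alpha',\beta',\theta',I')$. Along this orbit segment, $(x,I)$ stays within $\Pi(\delta+|y|)$ of $(x_n^\sigma(p^0),I^0)$.
\end{lemma}

\begin{proof}
\emph{The hyperbolic variables.} Let $I$ be complex with $|I-I^0|\le\eps^{14}$. Then $p=p^0+O(\eps^8)$, so by Cauchy estimates the transversality of Corollary~\ref{cor:splitting} persists. The variational equation $\xi_{n+1}=Df_p(x_n^\sigma)\xi_n$ has solutions $\xi^s,\xi^u$ tangent to the stable and unstable curves, of size one at $n=0$. Their determinant is constant, and at least $1/\Pi$ in modulus. We have
\[
Df_p(x_n^\sigma)=\operatorname{diag}(\mu^{-1},\mu)+O(|\mu|^{-|n|}).
\]
So $\mu^n\xi_n^s$ and $\mu^{-n}\xi_n^u$ are bounded on $\ZZ$, and lie within $O(|\mu|^{-|n|})$ of the $\alpha$-axis and the $\beta$-axis respectively. In view of the determinant, their norms are at least $1/\Pi$.

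This has two consequences. First, the Green function built from $\xi^s$ and $\xi^u$ is bounded by $\Pi|\mu|^{-|n-j|}$. Second, let $\hat\xi^s,\hat\xi^u$ be the multiples of $\xi^s,\xi^u$ normalized by $\alpha(\hat\xi^s_{-n_-})=\beta(\hat\xi^u_{n_+})=1$. They are bounded by $\Pi$ on the block, and all their other components at its two ends are $O(\Pi\delta^2)$. Hence the inhomogeneous variational equation, with $\alpha$ prescribed at the left end and $\beta$ at the right end, has a solution operator of norm at most $\Pi$ in the supremum norm.

The ends of the block are $O(\delta^2)$-close to $0$. For complex $|\alpha|,|\beta'|\le3\delta$, the contraction principle now gives an orbit segment of $f_p$,
\[
x_n=x_n^\sigma+\alpha\hat\xi_n^s+\beta'\hat\xi_n^u+O(\Pi\delta^2),
\]
which goes from a point $(\alpha,\beta)$ to a point $(\alpha',\beta')$. It is analytic in $(\alpha,\beta',I)$, and
\begin{equation}\label{eq:ends}
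|\beta|+|\alpha'|\le\Pi\delta^2 .
\end{equation}

\emph{The actions.} The increment of $\theta$ under $\PP_0$ along this segment is $\Theta(I)+O(\Pi\delta)$. Call $\varpi$ its value at $(\alpha,\beta',I)=(0,0,I^0)$, and write it as $\varpi+y$. By Lemma~\ref{lem:twist} and Cauchy estimates, $\pa y/\pa I$ is within $1/2$ of $D\Theta(I^0)$ on a ball of radius $1/\Pi$ around $I^0$, and $\|D\Theta(I^0)^{-1}\|\le1$. So for a suitable $\varrho=1/\Pi$ we can express $I$ as an analytic function of $(\alpha,\beta',y)$ for $|y|\le3\varrho$, with $|I-I^0|\le\Pi(\delta+|y|)$.

Since $\PP_0$ is symplectic, the form $\beta\,d\alpha+\alpha'\,d\beta'-(I-I^0)\cdot dy$ is closed. Let $\tilde W$ be its primitive which vanishes at the origin, and put $W_0(y)=\tilde W(0,0,y)$. Then $dW_0(0)=0$. For real $y$, the Hessian of $W_0$ is $-(\pa y/\pa I)^{-1}$, which is positive definite with eigenvalues between $1/\Pi$ and $\Pi$. By \eqref{eq:ends}, $|\tilde W-W_0|\le\Pi\delta^3$. Cauchy estimates complete the proof for $\PP_0$, on the domain $|\alpha|,|\beta'|\le2\delta$, $|y|\le2\varrho$.

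\emph{The remainder.} In the variables $(x,\eps^6\theta,p)$, the derivatives of $\PP_0$ are bounded uniformly in $\eps$. So $\bar n=O(\log(1/\eps))$ iterations amplify errors by at most a power of $1/\eps$. Hence, near the real segments just found, the first $\bar n$ iterates of $\PP$ and $\PP_0$ are $O(\eps^\infty)$-close. The derivatives of our parameterization are also bounded by powers of $1/\eps$. By the inverse function theorem, $(\alpha,\beta',\theta,y)$ therefore parameterize a piece of the graph of $\PP^{\bar n}$ over the domain of the statement, and $\beta,\alpha',I,I'$ change only by $O(\eps^\infty)$. Since $\PP$ is exact symplectic, the form
\[
\beta\,d\alpha+\alpha'\,d\beta'+(I-I^0)\cdot d\theta-(I'-I^0)\cdot d\theta'
\]
has a single valued primitive $W$ there. We choose the constant so that $W=\tilde W+O(\eps^\infty)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:shadow}]
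Mark the places where $\omega_n\ne0$. Add further marks, periodically, so that consecutive marks are between $2N$ and $4N$ places apart, and cut at the midpoints, rounded down. This associates with $\omega$ a periodic sequence of blocks. On each of them, $\bar x_n(\omega)$ is $O(\delta^2)$-close to the corresponding point of the block at $p^0$. Let $T=\lceil1/\delta\rceil$, and let $M>T$ be a period of the sequence of blocks. We index the blocks and the objects of Lemma~\ref{lem:gen} by $j\in\ZZ/M\ZZ$. By \eqref{eq:gen}, every interior critical point of
\[
\mathcal A=\sum_j\big(W_j(\alpha_j,\beta_{j+1},\theta^j,\theta^{j+1})-\alpha_j\beta_j\big)
\]
is a periodic orbit of $\PP$.

Multiply each $R_j$ by a cutoff function of $y$ which equals $1$ for $|y|\le\varrho/2$ and is supported in $|y|<\varrho$. Then $R_j$ is defined for all $(\theta^j,\theta^{j+1})\in\TT^2\times\TT^2$, and \eqref{eq:W} still holds. For any $\boldsymbol\theta=(\theta^j)\in(\TT^2)^M$, the equations
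\[
\beta_j=\pa_\alpha R_j,\qquad \alpha_{j+1}=\pa_{\beta'}R_j
\]
are the fixed point equations of a contraction of the cube $[-\delta,\delta]^{2M}$ in the supremum norm. Their solution is smooth in $\boldsymbol\theta$. It is a critical point of $\sum_j(R_j-\alpha_j\beta_j)$ with respect to the $\alpha_j$ and $\beta_j$. The critical value $\mathcal R(\boldsymbol\theta)$ thus satisfies
\begin{equation}\label{eq:Lip}
|\pa_{\theta^j}\mathcal R|=|\pa_{\theta^j}(R_{j-1}+R_j)|\le\Pi\delta^2,
\end{equation}
uniformly in $M$.

Put $y_j=\theta^{j+1}-\theta^j-\varpi_j\in\TT^2$. We minimize $\sum_jW_{0,j}(y_j)+\mathcal R(\boldsymbol\theta)$ over the compact set where $|y_j|\le\varrho$ for all $j$. Every point of $\TT^2=\RR^2/2\pi\ZZ^2$ has a representative of norm at most $5$, and $5/M<5/T<\varrho$. So this set is not empty: it contains a configuration in which all the $y_j$ are equal.

Take a minimizer and any $T$ consecutive indices. Let $Y$, with $|Y|\le5$, represent the sum of the corresponding $y_j$ in $\TT^2$. Replace each of these $y_j$ by $Y/T$. The new configuration is admissible, and differs from the old one in at most $T-1$ angles $\theta^j$. By minimality, \eqref{eq:W} and \eqref{eq:Lip},
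\[
\frac1\Pi\sum|y_j|^2\le\frac{25\,\Pi}{T}+5T\,\Pi\delta^2,
\]
where the sum runs over the $T$ chosen indices. Hence $|y_j|\le\Pi\sqrt\delta<\varrho/2$ for every $j$. Neither the constraints nor the cutoffs are active, so we have found a critical point of $\mathcal A$. By Lemma~\ref{lem:gen}, the left hand side of \eqref{eq:shadow} is at most $\Pi\sqrt\delta$ along the corresponding orbit. This is less than $\eps^{14}$ when $k$ is large.
\end{proof}

\section{Proofs of Lemma \ref{lem:inner} and Proposition \ref{prop:Melnikov}}\label{sec:computations}

\begin{proof}[Proof of Lemma \ref{lem:inner}]
Let $a$ and $e$ be the semi major axis and the eccentricity. Put
\[
X=Z+aE,\qquad Y=|q|\dot Z,\qquad \rho=|q|-a,\qquad \varsigma=q\cdot p,
\]
and recall that $E=(|p|^2-1/|q|)Z-\varsigma\dot Z$. When $a=1$ we have, in terms of the eccentric anomaly $\phi$,
\[
X=X_0\cos\phi+Y_0\sin\phi,\quad Y=\frac{dX}{d\phi},\quad \rho=-e\cos\phi,\quad \varsigma=e\sin\phi,\quad dt=(1+\rho)\,d\phi,
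\]
with $E=eX_0$ and $B:=X_0^2+Y_0^2=E^2-J^2$. In particular $X^2+Y^2=B$ and $\rho X+\varsigma Y=-E$. Let $[\cdot]$ denote the average over $\phi$. Monomials of odd degree in $(X,Y,\rho,\varsigma)$ have zero average, and
\begin{equation}\label{eq:moments}
\begin{gathered}{}
[X^2]=[Y^2]=\tfrac12B,\qquad [X^4]=3[X^2Y^2]=\tfrac38B^2,\qquad [\rho X]=[\varsigma Y]=-\tfrac12E,\\
{}[\rho X^3]=[\varsigma Y^3]=3[\rho XY^2]=3[\varsigma X^2Y]=-\tfrac38EB .
\end{gathered}
\end{equation}
Thus $\langle Z^2\rangle=\frac12B+2E^2$. We claim that
\[
\chi=-\tfrac12a^2XY+\tfrac83a^3EY+\tfrac16a\varsigma X^2+\tfrac12a^2\varsigma Y^2+a^3E^2\varsigma+a^2E\big(\tfrac74\varsigma X-\tfrac34\rho Y\big).
\]
Both sides scale like $a^{7/2}$, so it is enough to check this at $a=1$. Using $\varsigma Y=-E-\rho X$, the derivative of the right hand side with respect to $\phi$ is
\[
(1+\rho)\big(\tfrac12(X^2-Y^2)-2EX-E^2\big)=(1+\rho)(Z^2-\langle Z^2\rangle).
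\]
Its time average vanishes, because $[\chi]=\frac54eEY_0=-[\rho\chi]$. This proves the claim.

The derivation $\mathcal D=|q|\{Z,\cdot\}=|q|(\pa_{p_x}+\ii\pa_{p_y})$ annihilates $Z$, $\dot Z$ and $|q|$. At $a=1$ it satisfies
\[
\mathcal Da=2Y,\quad \mathcal DE=ZY,\quad \mathcal DX=(X+E)Y,\quad \mathcal DY=0,\quad \mathcal D\rho=-2Y,\quad \mathcal D\varsigma=(1+\rho)Z,
\]
with $Z=X-E$. Hence
\begin{align*}
\mathcal D\chi={}&Y^2\big(\tfrac16X+\tfrac{43}3E\big)
+\varsigma Y\big(\tfrac{29}{12}X^2+2Y^2+\tfrac{28}3EX+\tfrac{23}4E^2\big)\\
&-\tfrac34\rho Y^2(X+3E)
+(1+\rho)Z\big(\tfrac16X^2+\tfrac12Y^2+\tfrac74EX+E^2\big).
\end{align*}
Now $\frac12\langle\{Z^2,\chi\}\rangle=[Z\,\mathcal D\chi]$. By \eqref{eq:moments}, the four terms contribute respectively
\[
\tfrac1{48}B^2-\tfrac{43}6E^2B,\qquad
-\tfrac{11}{96}E^2B+\tfrac{23}8E^4,\qquad
\tfrac3{16}E^2B,\qquad
\tfrac18B^2-\tfrac{127}{96}E^2B+\tfrac98E^4 .
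\]
Their sum is $\frac7{48}B^2-\frac{101}{12}E^2B+4E^4$, which equals $\NN$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Melnikov}]
For the weight $k$, write $\widehat f=\lim_{\rho\to0^+}\int\ee^{-\rho|\tau|-2\ii kc\tau}f\,d\tau$. Differentiating $f$ multiplies $\widehat f$ by $2\ii kc$. The definition of $b$ therefore gives
\begin{equation}\label{eq:bz}
\widehat{bz^n}=c\Big(1-\frac k{2n}\Big)\widehat{z^n}\qquad(n\ge1).
\end{equation}

\emph{Weight $1$.} On the separatrix,
\[
Q_1=\sqrt{\tfrac32}\,\ee^{\ii(\varphi-2c\tau)}\big((1-5c^2)z+15z^3+\tfrac{20}3c\,bz\big).
\]
From $\ddot z=\lambda^2z-120z^3$ we get $\widehat{z^3}=(\frac15-\frac3{10}c^2)\widehat z$. With \eqref{eq:bz}, this gives
\[
\MM[Q_1]=\sqrt{\tfrac32}\,\ee^{\ii\varphi}\,\frac{24-37c^2}6\,\widehat z,\qquad\text{where}\quad
\widehat z=\pm\frac{\pi}{\sqrt{60}\,\cosh(\pi c/\lambda)} .
\]

\emph{Weight $4$.} By \eqref{eq:kozai}, $\{K,S\}=\dot S=40\ii zEJ+4\ii\Ga(5E^2+J^2)$. The brackets $\{E,J\}=0$, $\{z,E\}=-\ii J$ and $\{z,J\}=-\ii E$ give $\{z,S\}=-8\ii EJ$, and $\{\Ga,S\}=-2\ii S$. So
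\[
\{\{K,S\},S\}=8\,(25E^4+40E^2J^2-J^4).
\]
It remains to integrate $E^4$, $E^2J^2$ and $J^4$. Put
\[
\Xi=(1-c^2)\,\widehat{z^2}=\frac{2\pi c\,(1-c^2)}{15\sinh(4\pi c/\lambda)} .
\]
The second derivative of $z^2$ is $4\lambda^2z^2-360z^4$, so $\widehat{z^4}=\frac4{15}\Xi$. By \eqref{eq:bz}, $\widehat{bz^2}=0$ and $\widehat{bz^4}=\frac2{15}c\,\Xi$. Multiplying the last identity of \eqref{eq:zb} by $z^2$, and then by $bz^2$, we find
\[
\widehat{b^2z^2}=-\tfrac12\Xi,\qquad \widehat{b^3z^2}=-\tfrac12c\,\Xi .
\]
Finally, the derivative of $b^4$ is $-60\ii b^3z^2$, so $\widehat{b^4}=\frac{15}4\Xi$. By Lemma~\ref{lem:sep},
\[
\big(\MM[E^4],\ \MM[E^2J^2],\ \MM[J^4]\big)=\big(\tfrac35,\ -\tfrac12,\ \tfrac53\big)\,\Xi\,\ee^{4\ii\varphi}.
\]
Therefore $\MM[\NN]=-\frac{919}{144}\,\Xi\,\ee^{4\ii\varphi}$ and $\MM[\{\{K,S\},S\}]=-\frac{160}3\,\Xi\,\ee^{4\ii\varphi}$, and
\[
\MM[Q_4]=\Big(\frac5{12}-\frac{919}{864\,m}\Big)\,\Xi\,\ee^{4\ii\varphi},
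\]
which is the stated formula. The two integrals do not vanish, because $c^2<3/5<24/37$ and $m<1<919/360$.
\end{proof}

\end{document}
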